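\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{main}{Main Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbf N}
\newcommand{\bv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\near}{\mathrm{near}}
\newcommand{\far}{\mathrm{far}}
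\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\agm}{agm}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Pinch-off of a Stokes bubble]{Stability and memory in the pinch-off of a Stokes bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a gas bubble in a three-dimensional Stokes fluid, moving under surface tension. For an open set of smooth initial shapes, with no symmetry imposed, we prove that the bubble pinches off at a single point in finite time, that its neck has a parabolic asymptotic profile, and that the singularity has a unique blow-up limit. This limit is a cylinder over an ellipse whose eccentricity is inherited from the initial data. In particular, the neck need not become round.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show that surface tension can break a bubble in a very viscous liquid, and that it does so stably. For an open set of smooth closed initial surfaces, the solution of the Stokes free boundary problem \textsc{(i)} becomes singular in finite time, \textsc{(ii)} does so at exactly one point, \textsc{(iii)} has an explicit asymptotic profile and a unique blow-up limit there, and \textsc{(iv)} remembers the shape of its initial neck, so that it need not become rotationally symmetric. We first describe the problem and what was known about it.

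Let $D_t\subset\bR^3$ be the bubble, $\Gamma_t$ its boundary, and $\Omega_t$ its exterior. Let $n$ be the unit normal pointing into the liquid, and let $H=\dv_\Gamma n$. The stress of a velocity $u$ and a pressure $p$ is $\sigma(u,p)=2\bD u-pI$, where $\bD u$ is the symmetric gradient. We set viscosity and surface tension equal to one and measure pressure relative to that of the gas. The equations are
\begin{equation}\label{Stokes}
\begin{cases}
\dv\sigma(u,p)=0,\quad \dv u=0&\text{in }\Omega_t,\\
\sigma(u,p)n=Hn,\quad\text{normal velocity}=u\cdot n&\text{on }\Gamma_t,\\
u\to0,\quad p\to p_\infty(t)&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
The constant $p_\infty(t)$ is determined by conservation of volume, $\int_{\Gamma_t}u\cdot n=0$. The basic existence theory was developed for the companion problem in which the liquid is inside \cite{GP97,EP06}.

\begin{thmA}[G\"unther--Prokert]
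A sufficiently smooth Stokes drop has a unique evolution for a short time. If it starts near a ball, then it exists for all time and converges exponentially to a ball.
\end{thmA}

A bubble with a thin neck is instead expected to break. On the basis of experiments, simulations, and formal asymptotics, Doshi, Cohen, Zhang, Siegel, Howell, Basaran, and Nagel \cite{Doshi03} predict that an axisymmetric neck closes with radius close to $\frac12\{T-t+b(z-z_*)^2\}$, where $b$ depends on the initial data. See also \cite{BWT05} and the survey \cite{EF09}. Without axial symmetry, Howell and Siegel \cite{HS04} formally reduce the motion of a slender bubble to a planar Stokes flow for each cross-section. The planar problem has many exact solutions \cite{Hopper91,TV95}, including the following.

\begin{thmB}[Hopper]
An elliptical hole in a planar Stokes fluid that is free of stress at infinity shrinks to a point with constant axis ratio.
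\end{thmB}

Memory of asymmetry has also been observed for bubbles in water, where inertia dominates \cite{KMZN06}.

These works leave two questions open. Do solutions of \eqref{Stokes} actually pinch off? If so, does the singularity survive perturbations that break the symmetry, and does it restore the symmetry? We know of no published proof of pinch-off for \eqref{Stokes}, even for surfaces of revolution. Break-up has been proved for one-dimensional models of viscous filaments \cite{Renardy01}. For the free boundary Navier--Stokes equations there are splash singularities \cite{CCFGG19,CS19}, recently obtained for bubbles with surface tension by Giga and Gu \cite{GG26}. In a splash, two regular pieces of the boundary collide, and no neck shrinks. For collapsing cavities in an inviscid liquid, see Luo and Yang \cite{LY26}.

We answer both questions by adapting the approach of Gang and Knopf \cite{GK15} to mean curvature flow neckpinches without symmetry. They absorb every nondecaying mode of the linearization at a shrinking cylinder into parameters that give the size, position, tilt, and shape of the neck. Two coupled bootstrap arguments then show that the remainder decays and that the drift of the parameters is summable. In their problem the neck becomes round. Here Theorem~B supplies two more neutral modes, and summability of the drift leads to the opposite conclusion.

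Our theorem concerns necks that are already thin and not too far from round. We do not treat inertia, nor a positive gas viscosity, which is expected to change the last stage of the collapse \cite{LS98,Doshi03}.

The paper is organized as follows. Section~\ref{Prelim} contains notation, assumptions, and an outline of the proof, and Section~\ref{Evolve} records the evolution equations. The first bootstrap machine occupies Sections~\ref{First}--\ref{Inner}, and the second occupies Sections~\ref{Second}--\ref{Axial}. Section~\ref{Finish} completes the proof. Three lemmas are proved in the appendices.

To state the result, write $x=(x',z)\in\bR^2\times\bR$. A \emph{slice} $K(z,t)\subset\bR^2$ is the section of the neck of $D_t$ at height $z$, and its \emph{center} $c(z,t)$ is its Steiner point. A \emph{unit ellipse} is an ellipse centered at the origin whose semi-axes have arithmetic-geometric mean $\frac12$.

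\begin{main}
Suppose that $\Gamma_0$ satisfies Assumptions~[A1]--[A3] of Section~\ref{Assume}, with $N$ sufficiently large and $\ve$ sufficiently small. These assumptions define a nonempty $C^N$-open set of smooth surfaces.

\textsc{(i)} The solution of \eqref{Stokes} is smooth on a maximal interval $[0,T)$, where $T/\ve\to1$ as $\ve\to0$. Its velocity stays bounded, while the maximal curvature of $\Gamma_t$ is comparable to $(T-t)^{-1}$.

\textsc{(ii)} There is a single height $z_*$ at which the slices shrink to a point $x_*$. As $t\nearrow T$, the surfaces $\Gamma_t$ converge smoothly away from $x_*$, and $c(\cdot,t)$ converges in $C^2$ near $z_*$.

\textsc{(iii)} There are $b_*>0$ and an ellipse $\cE_*$ such that
\[
\frac{K(z,t)-c(z,t)}{T-t+b_*(z-z_*)^2}\longrightarrow\cE_*\qquad\text{as }z\to z_*,\ t\nearrow T.
\]
Let $e_*=(c_z(z_*,T),1)$. The surfaces $(T-t)^{-1}\{\Gamma_t-(c(z_*,t),z_*)\}$ converge locally smoothly to the cylinder $\partial\cE_*+\bR e_*$, whose orthogonal section is a unit ellipse.

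\textsc{(iv)} If $\cE_0$ is the ellipse in Assumption~[A1], then
\[
|b_*-1|+|e_*-(0,0,1)|+\operatorname{dist}(\cE_*,\cE_0)\le C\ve^{1/1200}.
\]
Thus if $\cE_0$ is not a disc and $\ve$ is small, none of these solutions is asymptotically rotationally symmetric.
\end{main}

For a surface of revolution about the $z$-axis, $\cE_*$ is the disc of radius $\frac12$, and Part~\textsc{(iii)} is the law predicted in \cite{Doshi03}.

\section{Preliminaries}\label{Prelim}

\subsection{Notation}\label{Notation}
Let $Q_\rho=\{|x'|\le\rho,\ |z|\le\rho\}$, $\nu=(\cos\theta,\sin\theta)$, and $\nu^\perp=\partial_\theta\nu$. We describe a convex slice by its support function $S(\theta,z,t)=\sup_{K(z,t)}x'\cdot\nu$.

A centered ellipse has support function $|A\nu|$, with $A$ symmetric and positive. By the inverse function theorem, for each small $m\in\mathbb C$ there is exactly one such function $E_m$ near $1$ with mean $1$ and second Fourier coefficient $m$. A nearly round slice therefore has a unique decomposition
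\begin{equation}\label{decomp}
\begin{gathered}
S=c\cdot\nu+s,\qquad s=h\,(E_m+\phi),\\
\phi\perp\{1,\cos\theta,\sin\theta,\cos2\theta,\sin2\theta\}.
\end{gathered}
\end{equation}
Here $h$, $c$, and $hm$ are linear in $S$. We call the ellipse with support function $c\cdot\nu+hE_m$ the \emph{fitted ellipse}, and $e=(c_z,1)$ the \emph{axis}. Translating the fitted ellipse along $e$ generates a cylinder. If $A_1,A_2$ are the semi-axes of its orthogonal section, we define the \emph{lifetime} of the slice by
\[
\tau(z,t):=2\agm(A_1,A_2)=h\,\Theta(m,c_z).
\]
By Gauss's integral formula for the arithmetic-geometric mean, $\Theta$ is smooth. Also $\Theta(0,0)=2$.

The \emph{inner region} is the part $\{|z|\le\delta\}$ of the neck. Statements about it are made for all sufficiently small $\delta$, with $\ve$ small in terms of $\delta$. We write $A\ls B$ if $A\le CB$ with $C$ independent of $\delta$, $\ve$, and time. We write $A\la B$ if for every $\eta>0$ one has $A\le C_\eta h^{-\eta}B$, provided that the integer $N$ below is at least some $N(\eta)$. Only finitely many values of $\eta$ are needed to close the bootstrap, so a finite $N$ suffices.

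\subsection{Main Assumptions}\label{Assume}
Let $\delta_0>0$ be a small absolute constant.
\begin{itemize}
\item[{[A1]}] $\cE_0$ is a unit ellipse whose axis ratio is within $\delta_0^2$ of one. We denote its support function by $S_{\cE_0}$.
\item[{[A2]}] $D_*$ is a compact region with connected exterior, whose boundary $\Gamma_*$ is smooth and embedded away from the origin. For some $\ell\in(0,\delta_0^2]$, it coincides in $Q_{2\ell}$ with $\{x'\in z^2\cE_0\}$.
\item[{[A3]}] $\Gamma_0$ is a smooth closed embedded surface. Outside $Q_{\ell/2}$, it is a normal graph over $\Gamma_*$ with $C^N$ norm less than $\ve^{1/2}$. Inside $Q_\ell$, its slices are convex, and
\[
\|S(\cdot,\cdot,0)-(\ve+z^2)S_{\cE_0}\|_{C^N(\bS^1\times[-\ell,\ell])}<\ve^2.
\]
\end{itemize}
For example, $\Gamma_0$ may be a dumbbell with two bulbs of arbitrary shape. The coefficient of $z^2$ has been normalized using the scaling $(x,t)\mapsto(\lambda x,\lambda t)$. Constants may depend on $D_*$. After fixing $D_*$, we choose an integer $k$, then $N$, then $\delta$, and finally $\ve$.

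Let $m_0$ be the value of $m$ for $\cE_0$. At $t=0$, Assumption~[A3] gives
\begin{equation}\label{initial}
|m-m_0|+\|\phi\|_{C^8(\bS^1)}+\|\tau-z^2\|_{C^2}+\|c\|_{C^2}\ls\ve\ls h,\qquad |m_z|\ls1,
\end{equation}
and $\tau=\ve+z^2+O(\ve^2)$.

\subsection{Strategy of the proof}
A round planar hole shrinks with radius $h=\frac12(T-t)$. Measured relative to $h$, the Fourier modes of a perturbation of its support function behave as follows.
\[
\begin{tabular}{ccc}
\emph{Mode}&\emph{Relative size}&\emph{Meaning}\\
$0$&$(T-t)^{-1}$&changes the lifetime $\tau$\\
$\pm1$&$(T-t)^{-1}$&moves the center $c$\\
$\pm2$&$1$&changes the eccentricity $m$\\
$|j|\ge3$&$(T-t)^{|j|-2}$&belongs to the remainder $\phi$
\end{tabular}
\]
As in \cite{GK15}, the orthogonality conditions in \eqref{decomp} remove every mode that fails to decay.

If $\tau_{zz}$ and $c_{zz}$ are bounded and the shape varies slowly, then near a slice of size $h$ the neck is almost a cylinder over lengths much smaller than $h^{1/2}$. The first machine deduces that each slice follows the planar flow up to an error that is a power of $h$. Hence $\phi$ decays, $\tau_t\approx-1$, and the drift of $m$ is integrable in time.

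To recover the bounds on $\tau_{zz}$ and $c_{zz}$, we must differentiate that error twice. Parabolic smoothing charges $h^{-1}$ for each derivative, which is too much. The second machine shows that an axial derivative costs only slightly more than $h^{-1/2}$. The reason is that $\partial_z^kS$ almost solves the linearized equation, whose growth rate $C_0/h$ is independent of $k$, while the weight $h^{k/2}$ decays at a rate proportional to $k/h$. Damping of high derivatives by scaling is a familiar device in blow-up problems \cite{MRRS22,BSV23}. Here it lets us avoid any spectral analysis in three dimensions.

\section{How the solution evolves}\label{Evolve}

\begin{lemma}\label{LWP}
For any smooth closed embedded $\Gamma_0$ with connected exterior, problem~\eqref{Stokes} has a unique smooth solution for a short time.
\end{lemma}

\begin{proof}
The argument is the standard one for drops \cite{GP97,EP06}. Korn's inequality and the Lax--Milgram lemma give a unique divergence-free $u\in\dot H^1(\Omega)$ with zero flux such that $\int_\Omega2\bD u:\bD\vp=-\int_\Gamma Hn\cdot\vp$ for all $\vp$ in the same class. The boundary condition fixes the additive constant in $p$.

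Write nearby surfaces as normal graphs of functions $\rho$. By Schauder theory and the implicit function theorem, \eqref{Stokes} becomes $\rho_t=\mathcal F(\rho)$, with $\mathcal F$ analytic from the little H\"older space $h^{j+1/2}$ to $h^{j-1/2}$ for each $j\ge3$. The operator $D\mathcal F(0)$ is pseudodifferential with principal symbol $-\frac12|\xi|-iu\cdot\xi$, so it generates an analytic semigroup on this scale of spaces. Maximal regularity \cite{Angenent90} gives a unique local solution, depending smoothly on parameters. Using as parameters a dilation of time and the translations $x\mapsto x+ta$, one finds that the solution is smooth for $t>0$. Since $j$ is arbitrary, it is smooth up to $t=0$.
\end{proof}

In the neck, $\Gamma_t$ is parameterized by $X=(S\nu+S_\theta\nu^\perp,z)$. Set $\bN=(\nu,-S_z)$ and $\varrho=S+S_{\theta\theta}$. Then $n\,dA=\bN\varrho\,d\theta\,dz$, and the boundary conditions become
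\begin{equation}\label{BC}
S_t=u(X)\cdot\bN,\qquad \sigma(X)\bN=H\bN,\qquad
H=\frac1{|\bN|^3}\Big\{\frac{|\bN|^2+S_{z\theta}^2}{\varrho}-S_{zz}\Big\}.
\end{equation}
The linearization of $-H$ with respect to $S$ is a second-order elliptic operator in $(\theta,z)$.

Green's formula expresses $(u,p-p_\infty)$ through a single layer with density $(H+p_\infty)n$ and a double layer with density $u$. The single layer of $n$ vanishes in $\Omega$, and $\int_\Gamma Hn\cdot\vp=\int_\Gamma\dv_\Gamma\vp$. Hence for $x\in\Omega$,
\begin{equation}\label{rep}
u(x)=\int_\Gamma\cK(x-X)\Psi\,dA,\qquad p(x)-p_\infty=\int_\Gamma\cK'(x-X)\Psi\,dA,
\end{equation}
where $\Psi=(I-n\otimes n,\ u\otimes n)$. The kernels $\cK$ and $\cK'$ are smooth away from the origin and homogeneous of degrees $-2$ and $-3$.

Finally, consider a smooth bounded convex set $O\subset\mathbb C$. Surface tension exerts no net force on it. So the planar version of the Stokes problem in \eqref{Stokes}, with $p_\infty=0$ and no volume constraint, has a unique solution with
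\begin{equation}\label{planardecay}
|x|\,|u|+|x|^2(|\nabla u|+|p|)\le C
\end{equation}
near infinity \cite{Mus}. This solution obeys uniform bounds when $O$ ranges over a smoothly bounded family. We call the motion of $\partial O$ with normal velocity $u\cdot n$ the \emph{planar flow}. Let $f(\zeta)=a\zeta+O(1)$, with $a>0$, map $\{|\zeta|>1\}$ conformally onto the exterior of $O$. Expand $\bar ff'=\sum_jB_j\zeta^j$ on $|\zeta|=1$, and set
\[
I_0=\frac1{2\pi}\int_{|\zeta|=1}\frac{|d\zeta|}{2|f'|},\qquad
\Lambda=a^{-4}\sum_{j\ge2}\frac{|B_j|^2}{j+1}.
\]
The quantities $a$, $I_0$, and $\Lambda$ are invariant under translations of $O$.

\begin{lemma}\label{Planar}
Under the planar flow, $\dot a=-aI_0$. If $\big||f'|/a-1\big|\le\frac1{20}$, then $\dot\Lambda\le-\frac3{4a}\Lambda$. A centered ellipse with semi-axes $A_1,A_2$ has $\Lambda=0$ and normal velocity $-I_0\,x\cdot n$, where $I_0^{-1}=2\agm(A_1,A_2)$.
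\end{lemma}

This lemma, which contains Theorem~B, is proved in Appendix~\ref{AppPlanar}.

Given a convex set $K'$ in the horizontal plane, the planar solution in $e^\perp$ extends to a solution outside the cylinder $K'+\bR e$ that is invariant along $e$. Let $F[K',e]$ be the resulting value of $u(X)\cdot\bN$, as a function of $\theta$. It is unchanged by translations and dilations of $K'$. By Lemma~\ref{Planar},
\begin{equation}\label{Fellipse}
F[K',e]=-hE_m/\tau\qquad\text{if $K'$ is the fitted ellipse and $e$ is the axis.}
\end{equation}

\section{The first bootstrap machine}\label{First}

\subsection{Inputs}
We assume that the solution is smooth on $[0,t_\#]$, where $t_\#\le2\ve$, and that it satisfies the following conditions there. The constant $\delta_1$ is small, depending only on $D_*$.
\begin{itemize}
\item[{[C0]}] Outside $Q_{\ell/2}$, the surface $\Gamma_t$ is a normal graph over $\Gamma_*$ with $C^8$ norm at most $\delta_1$. Inside $Q_\ell$, its slices are convex, $h>0$, and $|\tau-z^2|+|c|\le\ve^{1/2}$.
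\item[{[C1]}] For $|z|\le\ell$, one has $\|s/h-1\|_{C^8(\bS^1)}+|c_z|\le\delta_0$, and $h^{j-1}|\partial_\theta^i\partial_z^jS|\le1$ whenever $j\ge1$ and $i+j\le8$.
\item[{[C2]}] For $|z|\le\ell$, one has $1\le\tau_{zz}\le3$, $|c_{zz}|\le1$, and $|\partial_z(s/h)|\le h^{-1/2}$.
\end{itemize}
By \eqref{initial} and [A1]--[A3], these hold with strict inequalities at $t=0$.

The function $\tau$ is positive and convex, with an interior minimum, so $\tau_z^2\le6\tau$. Since $h=\tau/\Theta(m,c_z)$, it follows that
\begin{equation}\label{slender}
|h_z|+|s_z|\ls h^{1/2},\qquad h(z,t)\ls h(z_0,t)+(z-z_0)^2.
\end{equation}

\begin{definition}
Fix $t$ and $|z_0|\le\ell/2$, and let $h$, $c$, $e$ denote the values at $(z_0,t)$. The \emph{adapted frame} at $(z_0,t)$ has origin $(c,z_0)$ and has $h$ as its unit of length and of time. In this frame, we write points as $ye+(\xi,0)$ and put $r=|\xi|$. We denote the support function of the slices in the variable $\xi$ by $v(\theta,y)$, and set $\Omega_L=\Omega_t\cap\{r<L,\ |y|<L\}$.
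\end{definition}

In the adapted frame, $X=ye+Y$, where $Y=(v\nu+v_\theta\nu^\perp,0)$, and $S_z=v_y+c_z(z_0,t)\cdot\nu$. By \eqref{slender} and [C2], there is an absolute constant $\kappa>0$ such that
\begin{equation}\label{window}
|v-1|\le\tfrac1{10}\quad\text{and}\quad|v_y|\ls h^{1/2}\qquad\text{for }|y|\le L_0:=\kappa h^{-1/2}.
\end{equation}

\subsection{Outputs}
The \emph{local scale} at a point of $\Gamma_t$ is $h(z,t)$ in $Q_\ell$, and $1$ elsewhere.

\begin{theorem}\label{Regular}
Under Conditions~[C0]--[C2], one has $|u|+|p_\infty|\ls1$. Measured at the local scale, all derivatives of order at most $N-6$ of $\Gamma_t$, and of $u$ and $p$ near $\Gamma_t$, are bounded by constants depending only on the order and on $D_*$. For each $(z_0,t)$ in the inner region there is a bounded vector $V(z_0,t)$ such that, in the adapted frame,
\begin{equation}\label{decay}
r|u-V|+r^2(|\nabla u|+|p|)\la1\qquad\text{in }\Omega_{L_0/4}.
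\end{equation}
\end{theorem}

\begin{remark}\label{Interp}
Suppose that a function has bounded derivatives up to an order that tends to infinity with $N$, and is $\la h^\mu$ in $L^2$ of a region of unit size. By interpolation, each of its derivatives is then $\la h^\mu$ pointwise. We use this in adapted frames without further comment.
\end{remark}

Write $V=(V',V_3)$ and set $\bv=V'-V_3c_z$. Apply \eqref{decay} in two nearby frames, at a common point with $r$ comparable to $L_0$. This gives
\begin{equation}\label{Vconst}
|\bv(z,t)-\bv(z_0,t)|\la h^{1/2}\qquad\text{if }|z-z_0|\le\kappa h^{1/2}/16.
\end{equation}

\begin{theorem}\label{Ellipse}
Let $\alpha=\frac1{600}$. Under Conditions~[C0]--[C2], one has
\[
|\phi|+|h_t+h/\tau|+|\tau_t+1|+h|m_t|+|c_t-\bv|\la h^\alpha
\]
in the inner region. In particular, $-1\le h_t\le-\frac14$ there.
\end{theorem}

\subsection{Structure}
We use the local Schauder estimate for the traction problem \cite{ADN64,GM82}. If $(w,q)$ solves the Stokes system near a piece of boundary with bounded $C^{i+2}$ geometry, and $i\ge1$, then
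\begin{equation}\label{Schauder}
\|w\|_{C^i}+\|q\|_{C^{i-1}}\ls\|w\|_{L^2}+\|\sigma(w,q)n\|_{C^i},
\end{equation}
where the norms on the right are taken over a slightly larger region.

We also need two lemmas, proved in Appendices~\ref{AppRigid} and~\ref{AppSmooth}. The first says that a flow which decays away from a long tube is almost determined by its traction.

\begin{lemma}\label{Rigid}
In an adapted frame, let $100\le L\le L_0$, and let $(w,q)$ solve the Stokes system in $\Omega_L$, with
\[
r|w|+r^2(|\nabla w|+|q|)\le M\quad\text{in }\Omega_L,\qquad\|\sigma(w,q)n\|_{C^1(\Gamma\cap\{|y|<L\})}\le A.
\]
Then $|w|+|\nabla w|+|q|\ls ML^{-1/5}+AL^2$ in $\Omega_4$. The same holds for translates of these domains along $e$ within $\{|y|\le L_0\}$.
\end{lemma}

\begin{lemma}\label{Smooth}
Suppose that for $0\le t\le t_1\le1$, a smooth solution of the local equations in \eqref{Stokes} occupies $\{|x'|<2,\ 0<x_3-f(x',t)<2\}$, with free boundary $x_3=f$. Assume that $\|f\|_{C^3}+\|u\|_{C^2}+\|p\|_{C^1}\le M$ at each time. Then for every $j$, the norm $\|f(\cdot,t_1)\|_{H^j(B_1)}$ is bounded in terms of $j$, $M$, and either $1/t_1$ or $\|f(\cdot,0)\|_{H^j(B_2)}$.
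\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Regular}]
Fix $t$, put $M=1+\sup_\Gamma|u|$, and let $\rho<\ell/8$ be a constant to be chosen. Since $\int_\Gamma|H|\ls1$, we have
\[
2\|\bD u\|_{L^2}^2=-\int_\Gamma H\,u\cdot n\ls M.
\]
For small $\ve$, the Lipschitz character of the exterior domain $\Omega\setminus Q_{\rho/2}$ depends only on $\rho$. On that domain, the inequalities of Korn and Ne\v cas bound $\|u\|_{L^6}$, $\|\nabla u\|_{L^2}$, and $\|p-p_\infty\|_{L^2}$ by $C_\rho M^{1/2}$. Testing the boundary condition on a fixed patch gives $|p_\infty|\ls M^{1/2}$. Estimate~\eqref{Schauder} gives $|u|\le C_\rho M^{1/2}$ on $\Gamma\setminus Q_\rho$.

Now let $|z_0|\le\rho$, and work in the adapted frame. Split the integrals \eqref{rep} into near and far parts, using a cutoff in $y$ that equals one for $|y|\le L_0/2$ and vanishes for $|y|\ge L_0$. Include $p_\infty$ in the far part. For $r\ge2$,
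\[
r|u^\near|+r^2(|\nabla u^\near|+|p^\near|)\ls M.
\]
By \eqref{slender}, a slice that contributes to the far part has perimeter $\ls(z-z_0)^2$ in the original units. So for $r,|y|\le L_0/4$ and $j\ge1$, in the adapted frame,
\begin{equation}\label{far}
\begin{gathered}
|u^\far|\le\min\{CM,\ C\rho M+C_\rho M^{1/2}\},\\
|\nabla^ju^\far|+|\nabla^{j-1}p^\far|\ls Mh^{(j+1)/2}|\log h|.
\end{gathered}
\end{equation}

Set $V=u^\far(0)$. For $100\le L\le h^{-1/4}$, the pair $(u-V,p)$ satisfies the hypotheses of Lemma~\ref{Rigid}, with $CM$ in place of $M$ and with $A=C$. For $r\ge2$ this has just been shown. For $r\le2$ it follows from \eqref{Schauder}, because \eqref{rep} bounds $u$ locally in $L^2$ by $CM$. Hence on the slice at $z_0$,
\[
|u|\le C(\rho+L^{-1/5})M+CL^2+C_\rho M^{1/2}.
\]
Choose $L$ large and then $\rho$ small, so that $C(\rho+L^{-1/5})\le\frac12$ and $L\le h^{-1/4}$ for $|z_0|\le\rho$. This yields $M\ls1$. Estimate~\eqref{decay} follows, and so do the bounds for $u$ in $\Omega$ and for $p_\infty$.

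By \eqref{Schauder}, $u$ and $p$ are now bounded at the local scale in $C^3$ and $C^2$, respectively. The local equations are invariant under time-dependent translations, so we may follow a material point of $\Gamma$ backward in time. For a small fixed multiple of the local scale, or until $t=0$, that scale stays comparable and the surface stays a graph over a fixed plane. The initial surface has bounded derivatives at its own local scale. Lemma~\ref{Smooth} and \eqref{Schauder} therefore give the higher derivative bounds.
\end{proof}

\section{Improved estimates for the inner region}\label{Inner}

Here we prove Theorem~\ref{Ellipse}. We start by comparing the neck with a cylinder.

\begin{lemma}\label{Compare}
Let $(z_0,t)$ lie in the inner region, and let $K'$ be either the slice there or its fitted ellipse. Suppose that its support function $S'$ satisfies $|S'-S(\cdot,z_0,t)|\la h^{1+\mu}$, where $0<\mu\le\frac38$. Then at $(z_0,t)$,
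\[
\big|S_t-F[K',e]-\bv\cdot\nu\big|+h|S_{tz}|\la h^{\mu/15}.
\]
\end{lemma}

\begin{proof}
Work in the adapted frame, and let $L=h^{-\mu/3}$, so that $h^{1/2}L\le h^\mu$. By \eqref{window}, for $|y|\le L$ the surface is within distance $\la h^\mu$ of the cylinder $\partial K'+\bR e$, and the same is true of derivatives. Shrink this cylinder by a comparable amount, so that it lies inside the bubble for $|y|\le L$. Its planar solution $(u',p')$ is then defined in $\Omega_L$.

The pair $(u-V-u',\,p-p')$ has traction $\la h^\mu$ in $C^1$. By \eqref{planardecay} and \eqref{decay}, Lemma~\ref{Rigid} applies with $M\la1$. Thus
\[
\|u-V-u'\|_{C^1(\Omega_4)}\la L^{-1/5}+h^\mu L^2\ls h^{\mu/15}.
\]
The first estimate now follows from \eqref{BC}, because $V\cdot\bN=\bv\cdot\nu-V_3s_z$ and $|s_z|\ls h^{1/2}$. For the second, note that
\[
hS_{tz}=\partial_eu\cdot\bN+O(|Y_y|+|\bN_y|)
\]
in the adapted frame, and that $\partial_eu'=0$.
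\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ellipse}]
Fix $z_0$. The orthogonal section of $K(z_0,t)+\bR e$ is congruent to
\[
O(t)=(I+c_z\otimes c_z)^{-1/2}\big(K(z_0,t)-c\big).
\]
Apply Lemma~\ref{Compare} to the slice itself, with $\mu=\frac38$. It gives $h|c_{zt}|\la h^{1/40}$. It follows that the normal velocity of $\partial O(t)$ is that of the planar flow, plus that of a translation, plus an error $W$ that is $\la h^{1/40}$ together with its angular derivatives.

By the Kellogg--Warschawski theorem, the rescaled conformal map $f/a$ has bounded derivatives. If $\delta_0$ is small, it also satisfies the hypothesis of Lemma~\ref{Planar}, and $a$ is comparable to $h$. The contribution of $W$ to $f_t$ is $\zeta f'J$, where $J$ is holomorphic in $\{|\zeta|>1\}$, is real at infinity, and has $\re J=W/|f'|$ on the circle. This contribution is $\la h^{1/40}$ in $C^1$. So Lemma~\ref{Planar} gives $-\frac35\le\dot a\le-\frac25$ and, for every $0<\mu<\frac1{40}$,
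\[
\dot\Lambda\le-\frac3{4a}\Lambda+C_\mu a^{\mu-1}\Lambda^{1/2}.
\]
Hence $Z=a^{-\mu}\Lambda^{1/2}$ satisfies $a\dot Z\le-\frac14Z+C_\mu$. Since $Z(0)\ls1$ by \eqref{initial}, we conclude that $\Lambda^{1/2}\la h^{1/40}$.

Let $\Pi$ project onto the powers $\zeta^j$ with $j\ge2$. Since $1/f'$ contains only nonpositive powers,
\[
\Pi\bar f=\Pi\big(\Pi(\bar ff')/f'\big).
\]
Therefore $f$ differs from a map $a\zeta+f_0+f_1\zeta^{-1}$ by $\la h^{1+1/40}$. So the slice lies within that distance of an ellipse. The parameters in \eqref{decomp} depend smoothly on the low Fourier coefficients of $S$, and it follows that $|\phi|\la h^{1/40}$.

Now apply Lemma~\ref{Compare} to the fitted ellipse, with $\mu=\frac1{40}$. By \eqref{Fellipse},
\[
|S_t+hE_m/\tau-\bv\cdot\nu|\la h^\alpha.
\]
The Fourier coefficients of orders $0$, $1$, and $2$ give the estimates for $h_t$, $c_t$, and $m_t$. Finally, $\tau_t=\Theta h_t+O(h|m_t|+h|c_{zt}|)$, and $\Theta=\tau/h$ is close to $2$.
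\end{proof}

\section{The second bootstrap machine}\label{Second}

\subsection{Inputs}
Set $\gamma=\alpha/10$ and $\beta=\frac12+\gamma$. We use Conditions~[C0]--[C2], the outputs of the first machine, and one more condition, which involves an integer $k\ge11$.
\begin{itemize}
\item[{[Ck]}] For $|z|\le\ell$ and $0\le t\le t_\#$, one has $|\partial_z^kS|\le h^{1+\gamma-k\beta}$.
\end{itemize}
This holds with strict inequality at $t=0$, when $|\partial_z^kS|<\ve^2$.

\subsection{Outputs}

\begin{theorem}\label{TopOrder}
If $k$ is sufficiently large, depending only on $D_*$, then in the inner region
\[
|\partial_z^kS|\ls h^{\gamma/5}\,h^{1+\gamma-k\beta}.
\]
\end{theorem}

\begin{theorem}\label{Drift}
In the inner region,
\[
|\tau_{zzt}|+|c_{zzt}|+|m_t|\ls h^{\frac\alpha2-1},\qquad
|c_{zt}|+|m_z|+|\phi_z|\ls h^{\frac\alpha2-\frac12}.
\]
\end{theorem}

\section{Improved estimates for axial derivatives}\label{Axial}

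We work in the adapted frame at a point of the inner region. For $1\le j\le k$, define
\[
\omega_j=h^{\gamma+j(\frac12-\gamma)},\qquad\text{so that}\qquad
\omega_1=h^{1/2},\quad\omega_i\omega_j=h^\gamma\omega_{i+j}.
\]
Condition~[Ck] says that $|\partial_y^kv|\ls\omega_k$. Interpolating between this and \eqref{window} on intervals of length $h^{\gamma-1/2}$ gives
\begin{equation}\label{vj}
|\partial_y^jv|\ls\omega_j\qquad(1\le j\le k,\ |y|\le L_0).
\end{equation}
By Remark~\ref{Interp}, every further derivative of $\partial_y^jv$ is $\la\omega_j$. Let $(U_j,P_j)=\partial_e^j(u,p)$. These pairs solve the Stokes system exactly.

\begin{remark}\label{Chain}
Consider a smooth function of $\theta$, of finitely many derivatives of $v$, and of finitely many derivatives of $(u,p)$ evaluated at $X=ye+Y$. By the chain rule, its $j$-th derivative in $y$ consists of two kinds of terms.

The \emph{linear terms} are linear in $\partial_y^jv$, $(U_j,P_j)(X)$, and their derivatives. Their coefficients are those of the first variation, and do not depend on $j$.

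Each \emph{product term} is a bounded coefficient times at least two factors. The factors are derivatives of $\partial_y^iv$ or of $(U_i,P_i)$, with positive indices $i$ whose sum is $j$. If each factor is $\la\omega_i$, then the term is $\la h^\gamma\omega_j$.
\end{remark}

\subsection{The velocity field}

\begin{lemma}\label{Static}
For $1\le j\le k$ and each fixed $\vartheta<1$,
\[
r|U_j|+r^2(|\nabla U_j|+|P_j|)\la\omega_j\qquad\text{in }\Omega_{\vartheta L_0}.
\]
\end{lemma}

\begin{proof}
We use induction on $j$. The argument has finitely many steps, and at each we may decrease $\vartheta$ by an arbitrarily small amount. Differentiate the stress condition in \eqref{BC} $j$ times. By Remark~\ref{Chain}, the traction of $(U_j,P_j)$ is $\la\omega_j$ in $C^1$.

Suppose that $|U_j|+|\nabla U_j|+|P_j|\la M$ for $r<4$, where $M\ge\omega_j$ is a power of $h$. This holds with $M=1$ by Theorem~\ref{Regular}. Split \eqref{rep} as before, with a cutoff $\chi_1(y)$ at scale $L_0$, and absorb the area element into $\Psi$. Shifting the variable of integration gives
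\begin{equation}\label{shift}
\partial_e^ju^\near(x)=\iint\partial_\varsigma^j\Big|_{\varsigma=0}
\Big\{\cK\big(x-y'e-Y(\theta,y'+\varsigma)\big)\,(\chi_1\Psi)(\theta,y'+\varsigma)\Big\}\,d\theta\,dy',
\end{equation}
with similar formulas for the gradient and the pressure. We have $|\partial_y^i\chi_1|\ls h^{i/2}\le\omega_i$. So for $r\ge2$, Remark~\ref{Chain} shows that the integrand is $\la M\{r^2+(y-y')^2\}^{-1}$. For the gradient and the pressure, the exponent $-1$ becomes $-\frac32$. The far part is controlled by \eqref{far}. Therefore
\begin{equation}\label{spread}
r|U_j|+r^2(|\nabla U_j|+|P_j|)\la M\qquad\text{in }\Omega_{\vartheta L_0}.
\end{equation}

Given a small $\eta>0$, apply Lemma~\ref{Rigid} with $L=h^{-\eta}$, centered at each height. It allows us to replace $M$ by $\max\{Mh^{\eta/5},\,\omega_jh^{-2\eta}\}$. After finitely many repetitions, \eqref{spread} holds with $M=\omega_jh^{-2\eta}$. Since $\eta$ is arbitrary, the lemma follows.
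\end{proof}

\subsection{The derivative of highest order}

\begin{proof}[Proof of Theorem~\ref{TopOrder}]
Fix $z_0$. At each time we use the adapted frame, which we hold fixed when computing time derivatives. Let $g=\partial_y^kv$ and $(U,P)=(U_k,P_k)$. In this proof, $C$ and $O(\cdot)$ involve only the bounds of Theorem~\ref{Regular} up to a fixed low order, and so are \emph{independent of $k$}. The symbol $\fr$ denotes any nonnegative quantity that is $\la h^{\gamma/2}\omega_k$, with constants that may depend on $k$.

Differentiating \eqref{BC} $k$ times and using Remark~\ref{Chain}, we obtain
\begin{align}
\varrho\,\sigma(U,P)\bN&=-\dv(\mathsf G\nabla g)\,\bN+O(|g|+|\nabla g|)+R_1,\label{lin1}\\
g_t&=U\cdot\bN+\mathbf b\cdot\nabla g+b_0g+R_2.\label{lin2}
\end{align}
Here $\nabla g=(g_\theta,g_y)$, and $\mathsf G$ is symmetric and uniformly positive. The coefficients $\mathsf G$, $\mathbf b$, $b_0$, their first spatial derivatives, and $\mathsf G_t$ are bounded by $C$. The remainders and their derivatives are $\la h^\gamma\omega_k$.

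Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $L=h^{-\gamma}$ and $\chi=\chi_0(|y|/L)\chi_0(r/L)$. Write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\|\cdot\|_\Gamma$ for that of $L^2(d\theta\,dy)$ on $\Gamma$. Define
\[
\cQ=\iint\chi^2\big(\mathsf G\nabla g\cdot\nabla g+g^2\big)\,d\theta\,dy,\qquad\cD=\|\nabla(\chi U)\|.
\]
Since $L^{-1/2}=h^\gamma L^{1/2}=h^{\gamma/2}$, Lemma~\ref{Static} and \eqref{vj} give
\begin{equation}\label{errors}
\|U\nabla\chi\|+\big\|(|U|+|\nabla g|)\nabla\chi\big\|_\Gamma+\big\|\chi(|R_1|+|R_2|+|\nabla R_2|)\big\|_\Gamma\le\fr.
\end{equation}

\textsc{Step 1: the stress.} We claim that
\begin{equation}\label{step1}
\cD\le C\|\chi\bD U\|+\fr,\qquad\|\chi\,\sigma(U,P)\|\le C\cD+\fr.
\end{equation}
The first inequality follows from Korn's inequality \eqref{KN} on $\Omega_{4L}$. For the second, Lemma~\ref{Static} gives $|\nabla(\chi P)-\Delta(\chi U)|\la\omega_kL^{-1}r^{-2}$. For $\vp\in H^1_0(\Omega_{4L})$, integration along rays gives $\|\vp/r\|\ls\log L\,\|\nabla\vp\|$. Hence
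\[
\int r^{-2}|\vp|\ls L^{1/2}(\log L)^{3/2}\|\nabla\vp\|.
\]
So $\|\nabla(\chi P)\|_{H^{-1}}\le\cD+\fr$, and Ne\v cas's inequality \eqref{KN} proves the claim.

\textsc{Step 2: the trace.} We claim that
\begin{equation}\label{step2}
\|\chi U\|_\Gamma\le C(\cD+\cQ^{1/2})+\fr.
\end{equation}
The ordinary trace inequality outside a long tube loses a logarithm, which we cannot afford. We use \eqref{shift} with $j=k$ instead, on the cylinder $\{r=r_1\}$, where $r_1$ is a large constant.

The linear terms in \eqref{shift} involve only $U$, $g$, $\nabla g$, and $g_{\theta\theta}$. We integrate the last of these by parts in $\theta$. The product terms, the terms with a derivative on $\chi_1$, and the far part contribute $\la h^\gamma\omega_k$. Up to that error,
\[
|U(x)|\le C\iint\chi_1(y')\frac{|U|+|g|+|\nabla g|}{r_1^2+(y-y')^2}\,d\theta\,dy'.
\]
Multiply by $\chi(y)$, and use $\chi(y)\le\chi(y')+C|y-y'|/L$. The last term contributes $\la\omega_k/L$ pointwise. Let $\|\cdot\|_{r_1}$ be the $L^2$ norm on $\{r=r_1\}$ with respect to angle and height. Young's convolution inequality gives
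\[
\|\chi U\|_{r_1}\le Cr_1^{-1}\big(\|\chi U\|_\Gamma+\cQ^{1/2}\big)+\fr.
\]
On the other hand, integration along rays gives
\[
\|\chi U\|_\Gamma\le C\|\chi U\|_{r_1}+C(\log r_1)^{1/2}\cD.
\]
Taking $r_1$ large, independently of $k$, proves \eqref{step2}.

\textsc{Step 3: the energy.} Test the Stokes system for $(U,P)$ with $\chi^2U$. Insert \eqref{lin1} in the boundary term, integrate by parts on $\Gamma$, and use \eqref{errors}. The result is
\begin{multline*}
2\|\chi\bD U\|^2+\iint\chi^2\,\mathsf G\nabla g\cdot\nabla(U\cdot\bN)\\
\le\fr\,\|\chi\sigma(U,P)\|+(C\cQ^{1/2}+\fr)\|\chi U\|_\Gamma+\fr\,\cQ^{1/2}.
\end{multline*}
Substitute for $U\cdot\bN$ from \eqref{lin2}. After an integration by parts, the transport term contributes at most $C\cQ+\fr\cQ^{1/2}$, and so do the terms $b_0g$ and $R_2$. Equation~\eqref{lin2} also gives
\[
\iint\chi^2gg_t\le C\cQ+\cQ^{1/2}\big(C\|\chi U\|_\Gamma+\fr\big).
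\]
We add these inequalities, use \eqref{step1} and \eqref{step2}, and absorb $\cD$ on the left. This leaves
\begin{equation}\label{step3}
\iint\chi^2\big(\mathsf G\nabla g\cdot\nabla g_t+gg_t\big)\le C\cQ+\fr^2.
\end{equation}

\textsc{Step 4: integration in time.} Return to the original variables, with $h=h(z_0,t)$ and $G=\partial_z^kS=h^{1-k}g$. The quantity $\tilde\cQ=h^{2-2k}\cQ$ is the integral, against $\chi^2h^{-1}d\theta\,dz$, of a positive quadratic form in $(G,G_\theta,hG_z)$. The coefficients of this form do not involve $k$, and their time derivatives are at most $C/h$. Here $\chi=\chi_0(|z-z_0|/h^{1-\gamma})$. Since $-1\le h_t\le-\frac14$, we have $\chi_t\le0$. So \eqref{step3} yields
\[
h\frac{d}{dt}\tilde\cQ\le C_0\tilde\cQ+C_kh^{-\lambda},\qquad\text{where}\quad
h^{-\lambda}:=h^{\gamma/2}\,h^{2(1+\gamma-k\beta)}.
\]
The constant $C_0$ is independent of $k$, and $\lambda\ge k-3$. Fix $k\ge4C_0+11$. Then
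\[
h\frac d{dt}\big(h^\lambda\tilde\cQ\big)\le-h^\lambda\tilde\cQ+C_k.
\]
By [A3], $h^\lambda\tilde\cQ\ls1$ at $t=0$, and hence at all times. This says that $\cQ^{1/2}\ls h^{\gamma/4}\omega_k$. By Remark~\ref{Interp}, $|g|\ls h^{\gamma/5}\omega_k$ at $y=0$, which is the assertion of the theorem.
\end{proof}

\subsection{The finite-dimensional part of the decomposition}

\begin{proof}[Proof of Theorem~\ref{Drift}]
In the original variables, \eqref{vj} gives $|\partial_z^js|\ls h^{1-j\beta}$ for $1\le j\le k$, and $|\partial_z^jc|\ls h^{1-j\beta}$ for $2\le j\le k$. Lemma~\ref{Static} and Remark~\ref{Chain}, applied to the first equation of \eqref{BC}, give $|\partial_z^jS_t|\la h^{-j\beta}$ for $0\le j\le k$.

Let $\psi$ be any of the functions
\[
\tau_t+1,\qquad c_t-\bv(z_0,t),\qquad hm_t,\qquad\phi.
\]
By the chain rule, $|\partial_z^{k-1}\psi|\la h^{-(k-1)\beta}$. By Theorem~\ref{Ellipse} and \eqref{Vconst}, $|\psi|\la h^\alpha$ for $|z-z_0|\le h^\beta$. Interpolation on that interval gives
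\[
|\partial_z^j\psi|\la h^{\alpha(1-\frac j{k-1})-j\beta}.
\]
Since $k\ge11$ and $\gamma=\alpha/10$, it follows that $|\partial_z^j\psi|\ls h^{(\alpha-j)/2}$ for $j\le2$.

This proves every estimate except the one for $m_z$. It also gives $|m_{zt}|\ls h^{(\alpha-3)/2}$. Integrating this in time, using $h_t\le-\frac14$ and \eqref{initial}, completes the proof.
\end{proof}

\section{Proof of the Main Theorem}\label{Finish}

\begin{proof}[Proof of the Main Theorem]
We first show that if [C0]--[C2] and [Ck] hold on $[0,t_\#]$, then they hold there with strict inequalities and a uniform margin.

In the inner region, $h(z,t)\ge\frac14(t_2-t)$ for $t\le t_2\le t_\#$. Integrating the estimates of Theorem~\ref{Drift} therefore gives
\begin{equation}\label{Cauchy}
\big|(\tau_{zz},c_{zz},c_z,m)(z,t_2)-(\tau_{zz},c_{zz},c_z,m)(z,t_1)\big|\ls|t_2-t_1|^{\alpha/2}.
\end{equation}
Combined with \eqref{initial}, this shows that
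\begin{equation}\label{memory}
|\tau_{zz}-2|+|c_{zz}|+|c_z|+|m-m_0|\ls\ve^{\alpha/2}.
\end{equation}
By Theorems~\ref{Ellipse} and~\ref{Drift},
\[
\|\phi\|_{C^8(\bS^1)}+h^{1/2}|\partial_z(s/h)|\ls h^{\alpha/2},
\]
while $\|E_{m_0}-1\|_{C^8}\le\delta_0/4$ by [A1]. The derivatives of $v_y$ are $\la h^{1/2}$, which together with \eqref{memory} improves the second part of [C1]. Theorem~\ref{TopOrder} improves [Ck]. Since $h\ls\delta^2$, we can fix $\delta$ so small that [C1], [C2], and [Ck] hold with a margin in the inner region, for all small $\ve$.

Outside $Q_{\delta/2}$, Theorem~\ref{Regular} bounds the speed of $\Gamma_t$, and its derivatives up to order $N-6$, in terms of $\delta$. Since $t\le2\ve$, this part of $\Gamma_t$ tends to $\Gamma_*$ in $C^{N-7}$ as $\ve\to0$. The surface $\Gamma_*$ satisfies the relevant inequalities strictly, so $\Gamma_t$ does too, provided that $N\ge k+20$ and $\ve$ is small. Finally, $|\tau_t|+|c_t|\ls1$ for $|z|\le\ell$, so
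\begin{equation}\label{position}
|\tau-z^2|+|c|\ls\ve.
\end{equation}
This improves [C0].

Let $T$ be the supremum of the admissible times $t_\#$. By Lemma~\ref{LWP}, $T>0$. At $z=0$ we have $\tau>0$ and $\tau_t=-1+O(\ve^{\alpha/2})$. Hence $T\le(1+o(1))\ve<2\ve$. Suppose that $h$ had a positive lower bound on $[0,T)$. Then by Lemma~\ref{Smooth}, $\Gamma_t$ would converge to a smooth embedded surface satisfying all the conditions strictly. Lemma~\ref{LWP} would continue the solution, together with the conditions, past $T$. So $\inf h=0$.

By \eqref{Cauchy} and the bounds on $\tau_t$ and $c_t$, the functions $\tau$ and $c$ converge in $C^2[-\delta,\delta]$ as $t\nearrow T$, and $m$ converges uniformly. The limit $\tau(\cdot,T)$ is nonnegative and strictly convex, with minimum zero. It therefore has exactly one zero $z_*$, and $z_*^2\ls\ve$ by \eqref{position}. Integrating $\tau_t$ at $z_*$ gives $T\ge(1-o(1))\ve$.

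The curvature of $\Gamma_t$ is at most a constant times the inverse of the local scale, which is $\ls(T-t)^{-1}$. At $z_*$ it is comparable to $(T-t)^{-1}$. Away from $x_*=(c(z_*,T),z_*)$, the local scale stays positive, and Lemma~\ref{Smooth} gives smooth convergence. This proves Parts~\textsc{(i)} and~\textsc{(ii)}.

Set $b_*=\frac12\tau_{zz}(z_*,T)$. By Theorem~\ref{Ellipse}, as $(z,t)\to(z_*,T)$,
\[
\tau(z,t)=\tau(z,T)+(1+o(1))(T-t)=(1+o(1))\big\{T-t+b_*(z-z_*)^2\big\}.
\]
Moreover, $s/\tau=(E_m+\phi)/\Theta(m,c_z)$ and $\phi\to0$. So $s/\tau$ converges to the support function of an ellipse $\cE_*$. By the definition of $\Theta$, the orthogonal section of $\cE_*+\bR e_*$ is a unit ellipse. Estimate~\eqref{window} at $z_0=z_*$ gives convergence to the cylinder, and Lemma~\ref{Smooth} makes that convergence smooth. This proves Part~\textsc{(iii)}.

Part~\textsc{(iv)} follows from \eqref{memory} at $(z_*,T)$.
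\end{proof}

\appendix

\section{Proof of Lemma~\ref{Planar}}\label{AppPlanar}

Equations~\eqref{Hopper} and~\eqref{moments} below are known \cite{Hopper91,TV95,CHK97}. We derive them to fix the normalization.

\begin{proof}[Proof of Lemma~\ref{Planar}]
Let $x$ be the complex coordinate. By the Kolosov--Muskhelishvili formulas \cite{Mus}, there are bounded holomorphic functions $\Phi_1,\Phi_2$ outside $O$ such that
\[
2u=\Phi_1-x\overline{\Phi_1'}-\overline{\Phi_2},\qquad\text{and}\qquad
\Phi_1+x\overline{\Phi_1'}+\overline{\Phi_2}=n\quad\text{on }\partial O.
\]
The second identity is the integrated traction condition. Thus $u=\Phi_1-\frac12n$ on $\partial O$, where $n=\zeta f'/|f'|$.

Let $I(\zeta)$ be holomorphic in $\{|\zeta|>1\}$, with $\re I=1/(2|f'|)$ on the circle and $I(\infty)=I_0$. The function $\Phi_1\circ f-\zeta f'I$ has normal component $u\cdot n$, and it equals $-aI_0\zeta+O(1)$ at infinity. It is therefore $\dot f$. In particular, $\dot a=-aI_0$.

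Conjugate the traction condition and multiply it by $f'$. On the circle this gives
\[
f'\,\overline{\Phi_1\circ f}+\bar f\,(\Phi_1\circ f)'+f'\,\Phi_2\circ f=|f'|/\zeta.
\]
Substitute $\Phi_1\circ f=\dot f+\zeta f'I$, and use $\bar I=|f'|^{-1}-I$ and $\partial_\zeta\bar f=-\zeta^{-2}\overline{f'}$ along the circle. With $B=\bar ff'$, we find that
\begin{equation}\label{Hopper}
\dot B+\partial_\zeta(\zeta IB)=-f'\,\Phi_2\circ f.
\end{equation}
The right side contains only nonpositive powers of $\zeta$. Hence
\begin{equation}\label{moments}
\dot B_j=-(j+1)(IB)_j\qquad(j\ge1).
\end{equation}

Let $B_+=\sum_{j\ge2}B_j\zeta^j$. Since $I$ contains only nonpositive powers, $(IB)_j=(IB_+)_j$ for $j\ge2$. Therefore
\[
\frac d{dt}\sum_{j\ge2}\frac{|B_j|^2}{j+1}
=-\frac1\pi\int_{|\zeta|=1}\re I\,|B_+|^2\,|d\zeta|
\le-6\,(\min\re I)\sum_{j\ge2}\frac{|B_j|^2}{j+1}.
\]
So $\dot\Lambda\le(4I_0-6\min\re I)\Lambda$. Under the hypothesis on $|f'|$, the coefficient is at most $(\frac{40}{19}-\frac{20}7)/a<-\frac3{4a}$.

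For a centered ellipse, $f=a\zeta+f_1\zeta^{-1}$. Then $B_+=0$ and $B_1=a\bar f_1$, and \eqref{moments} gives $\dot B_+=0$ and $\dot B_1=-2I_0B_1$. The positive powers in $\bar f=B/f'$ are those of $(B_1\zeta+B_+)/f'$. It follows that $\dot f+I_0f$ is constant, and the constant vanishes by central symmetry. Gauss's formula gives the value of $I_0$.
\end{proof}

\section{Proof of Lemma~\ref{Rigid}}\label{AppRigid}

By \eqref{window}, for $4\le L\le L_0$ the domain $\Omega_L$ is uniformly bi-Lipschitz equivalent to $\{1<r<L,\ |y|<L\}$. So it is a John domain, with a constant independent of $L$. On a John domain, every $q\in L^2$ of mean zero is the divergence of some $\vp\in H^1_0$ with $\|\nabla\vp\|_{L^2}\le C\|q\|_{L^2}$, where $C$ depends only on the John constant \cite{ADM06}. By duality, $\|q-\bar q\|_{L^2}\ls\|\nabla q\|_{H^{-1}}$, where $\bar q$ is the mean of $q$ and $H^{-1}$ is dual to the norm $\|\nabla\vp\|_{L^2}$.

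Korn's inequality follows by applying this to $\nabla w$, and the Sobolev--Poincar\'e inequality also holds uniformly on John domains. In particular, if $q$ and $w$ vanish on a fixed fraction of $\Omega_L$, then
\begin{equation}\label{KN}
\|q\|_{L^2}\ls\|\nabla q\|_{H^{-1}},\qquad\|w\|_{L^6}\ls\|\nabla w\|_{L^2}\ls\|\bD w\|_{L^2},
\end{equation}
with absolute constants.

\begin{proof}[Proof of Lemma~\ref{Rigid}]
Let $\mathcal N(\rho)=\|\nabla w\|_{L^2(\Omega_\rho)}+\|q\|_{L^2(\Omega_\rho)}$. For $\rho\in\{L,L/4\}$, choose a cutoff $\chi$ that equals one on $\Omega_{\rho/4}$, vanishes outside $\Omega_{\rho/2}$, and satisfies $|\nabla\chi|\ls L^{-1}$. Then $\|w\nabla\chi\|_{L^2}^2\ls M^2L^{-1}\log L$.

Test the system with $\chi^2w$ and apply \eqref{KN}. The boundary term is $\ls AML$. The pressure is controlled up to a constant by $\nabla w$, because $\nabla q=\Delta w$. The constant is controlled because $|q|\ls ML^{-2}$ for $r\ge\rho/8$. We obtain
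\[
\mathcal N(\rho/4)^2+\|w\|_{L^2(\Omega_6)}^2\ls
\frac1L\int_{\Omega_\rho}|\sigma(w,q)|\,|w|+M^2\frac{\log L}L+AML.
\]
For $\rho=L$, the pointwise bounds show that the first term on the right is $\ls M^2$. Hence $\mathcal N(L/4)\ls M+AL$. For $\rho=L/4$, the Cauchy--Schwarz inequality now bounds that term by a multiple of $(M+AL)M(L^{-1}\log L)^{1/2}$. Thus
\[
\|w\|_{L^2(\Omega_6)}^2\ls M^2L^{-2/5}+AML\ls M^2L^{-2/5}+A^2L^4.
\]
Estimate~\eqref{Schauder} completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{Smooth}}\label{AppSmooth}

\begin{proof}[Proof of Lemma~\ref{Smooth}]
Replace $x_3$ by $x_3-f$. The gradient becomes
\[
\nabla^f=(\partial_1-f_{x_1}\partial_3,\ \partial_2-f_{x_2}\partial_3,\ \partial_3).
\]
With $\bN=(-\nabla f,1)$, the equations are $\nabla^f\cdot u=0$, $f_t=u\cdot\bN$, and
\[
\int\sigma:\nabla^f\vp+\int_{x_3=0}H\,\bN\cdot\vp=0,\qquad
H=-\dv\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}.
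\]
Let $\partial^j$ denote the collection of horizontal derivatives of order $j$. Define
\[
\cA_j(t)=1+\|f\|_{H^{j+1/2}}+\sum_{i<j}\|\partial^i(\nabla u,p)\|_{L^2},
\]
with norms taken over boxes that shrink slightly as $j$ increases. By hypothesis, $\cA_2$ is bounded. We show that a bound for $\cA_j$ in $L^2(dt)$ gives bounds for $\cA_{j+1}$ in $L^2(dt)$ and for $f$ in $L^\infty(dt;H^{j+1})$, on a smaller box. The lemma then follows by induction.

Let $\chi$ be a cutoff. We take it to be independent of time if the initial bound is available. Otherwise we let it vanish at the start of the time interval on which $\cA_j$ is controlled. Put
\[
(U,P,g)=\chi\,\partial^j(u,p,f),\qquad\cH=-\dv(\mathsf a\nabla g),\qquad\cB=\cA_j+\|\nabla g\|_{L^2},
\]
where $\mathsf a$ is the Hessian of $\sqrt{1+|\cdot|^2}$ at $\nabla f$. Let $u'$ be the horizontal velocity. Differentiating the equations gives
\begin{gather}
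\Big|\int\sigma^f(U,P):\nabla^f\vp+\int_{x_3=0}\cH\,\bN\cdot\vp\Big|\ls\cB\,\|\vp\|_{H^1},\label{sm1}\\
\|\nabla^f\cdot U\|_{L^2}+\|g_t+u'\cdot\nabla g-U\cdot\bN\|_{H^{1/2}}\ls\cB.\label{sm2}
\end{gather}
To verify these, use the standard product estimate
\[
\|\partial^aF_1\,\partial^bF_2\|_{H^s}\ls\|F_1\|_{L^\infty}\|F_2\|_{H^{a+b+s}}+\|F_2\|_{L^\infty}\|F_1\|_{H^{a+b+s}}\qquad(s\ge0)
\]
on horizontal planes, and count derivatives as follows.
\begin{itemize}
\item The commutators in the bulk contain at most $j-1$ horizontal derivatives of $(\nabla u,p)$. Apart from bounded multiples of $\chi\nabla\partial^jf$, they contain at most $j$ derivatives of $f$. So they are $\ls\cB$ in $L^2$.
\item In the term where $\nabla\chi$ multiplies $j$ derivatives of the stress, we move one derivative onto $\vp\nabla\chi$.
\item The boundary commutators in \eqref{sm1} contain at most $j+1$ derivatives of $f$, and the derivatives of order $j+1$ have Lipschitz coefficients. So they are $\ls\cA_j$ in $H^{-1/2}$.
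\item The commutators in the kinematic equation contain at most $j$ derivatives of $f$ and $j-1$ derivatives of $u$. By the trace theorem, they are $\ls\cA_j$ in $H^{1/2}$.
\end{itemize}

Since $U$ and $P$ vanish on a fixed part of the box, \eqref{sm1} and Ne\v cas's inequality give $\|P\|_{L^2}\ls\|\nabla U\|_{L^2}+\cB$. Taking $\vp$ vertical in \eqref{sm1} gives the same bound for $\|\cH\|_{H^{-1/2}}$. By ellipticity, it also holds for $\|g\|_{H^{3/2}}$.

Now take $\vp=U$ in \eqref{sm1}, and use \eqref{sm2} and Korn's inequality. Let $\cQ=\int\mathsf a\nabla g\cdot\nabla g$. Because $\mathsf a_t$, $\nabla\mathsf a$, $u'$, and $\nabla u'$ are bounded,
\[
\int\cH\,(g_t+u'\cdot\nabla g)=\frac12\frac{d\cQ}{dt}+O(\cQ).
\]
We conclude that, for some $c_1>0$,
\[
\frac{d\cQ}{dt}+c_1\big(\|\nabla U\|_{L^2}^2+\|P\|_{L^2}^2+\|g\|_{H^{3/2}}^2\big)\ls\cQ+\cA_j^2.
\]
Gr\"onwall's inequality completes the inductive step.
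\end{proof}

\end{document}
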